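\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}\newcommand{\PP}{\mathbb P}
\newcommand{\cE}{\mathcal E}\newcommand{\cR}{\mathcal R}\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}\newcommand{\cB}{\mathcal B}\newcommand{\Tdl}{\mathcal T_\delta}
\newcommand{\dx}{\partial_x}\newcommand{\dt}{\partial_t}
\newcommand{\eps}{\varepsilon}\newcommand{\les}{\lesssim}
\newcommand{\ft}{\widehat}\newcommand{\cj}{\overline}\newcommand{\ind}{\mathbf 1}
\newcommand{\hi}{\mathrm{hi}}\newcommand{\lo}{\mathrm{lo}}
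\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[Invariant measures for ILW]{Invariant measures for the intermediate long wave equation at every regularity above $H^{-1/2}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\mu_\sigma$ be the Gaussian measure on the circle with covariance $|\dx|^{-2\sigma}$. For every depth and every $\sigma>0$, we construct a probability measure which is equivalent to $\mu_\sigma$ and invariant under the intermediate long wave equation (ILW). This covers all the spaces $H^s$, $s>-\frac12$, and yields invariance of the Gibbs measure. The proof treats both ILW and its spectral problem as perturbations of their Benjamin-Ono (BO) counterparts. It also shows that every $\mu_\sigma$ is quasi-invariant under skew-adjoint perturbations of BO of order zero, such as the Smith equation. Finally, we prove convergence of the densities in the deep-water limit.
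\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the statistical behavior of the intermediate long wave equation (ILW) on $\T=\R/(2\pi\Z)$:
\begin{equation}\label{ILW}
\dt u=\Tdl\dx^2u-\delta^{-1}\dx u-\dx(u^2).
\end{equation}
Here $u$ is real-valued with mean zero, $\delta>0$ is the depth of the fluid, and $\Tdl$ has symbol $-i\coth(\delta n)$. At $\delta=\infty$, the operator $\Tdl$ is the Hilbert transform $\mathcal H$ and \eqref{ILW} is the Benjamin-Ono equation (BO). We also consider
\begin{equation}\label{pBO}
\dt u=X(u)+Au,\qquad X(u)=\mathcal H\dx^2u-\dx(u^2),
\end{equation}
where $A$ has symbol $ia(n)$ with $a$ real, odd and bounded. We call such an $A$ \emph{admissible}, and set $\|A\|=\sup|a|$. In a frame moving at speed $\delta^{-1}$, ILW is \eqref{pBO} with
\[
A=A_\delta,\qquad a_\delta(n)=\frac{2n|n|}{e^{2\delta|n|}-1},\qquad \|A_\delta\|\le\delta^{-2}.
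\]
Other examples, not known to be integrable, are the Smith equation \cite{Sm}, where $a(n)=n(\sqrt{1+n^2}-|n|)$, and the model with two depths in \cite{KKD}.

Given $\sigma>0$, let $\mu_\sigma$ be the law of
\[
\sum_{n\ne0}\frac{g_n}{|n|^\sigma}e^{inx},
\]
where $(g_n)_{n\ge1}$ are independent complex Gaussians with $\E|g_n|^2=1$, and $g_{-n}=\cj{g_n}$. It lives on $H^s(\T)$ exactly when $s<\sigma-\frac12$. Throughout, we fix
\begin{equation}\label{gamma}
s=\gamma-\tfrac12,\qquad 0<\gamma<\tfrac12\min(\sigma,1),
\end{equation}
and write $B_K$ for the open ball of radius $K$ in the space $H^s_0$ of real mean-zero elements of $H^s(\T)$. By the work of Gassot and Laurens \cite{GL}, the equations \eqref{ILW} and \eqref{pBO} define global flows $\Phi^\delta_t$ and $\Phi_t$ on $H^s_0$.

Our first result is the following.

\begin{theorem}\label{THM:1}
Let $\sigma>0$ and $0<\delta<\infty$. There is a probability measure on $H^s_0$ which is invariant under the ILW flow and equivalent to $\mu_\sigma$.

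More precisely, for each $K\ge1$ there is a function $R_\delta=R_{\delta,\sigma,K}$ on $B_K$, with $e^{|R_\delta|}\in L^p(B_K,\mu_\sigma)$ for all $p<\infty$, such that $\ind_\Omega\, e^{-R_\delta}d\mu_\sigma$ is invariant whenever $\Omega\subset B_K$ is an invariant Borel set.
\end{theorem}

The condition $\sigma>0$ says exactly that $\mu_\sigma$ lives on some $H^s$ with $s>-\frac12$. Below $H^{-1/2}$, ILW is ill-posed \cite{CFLOP}.

Earlier constructions of this kind rest on the polynomial conservation laws, and so require $2\sigma$ to be an integer. For BO, they are due to Tzvetkov \cite{Tz10} and Deng \cite{Deng} when $\sigma=\frac12$, and to Tzvetkov, Visciglia and Deng \cite{TV1,TV2,DTV} when $\sigma=1,\frac32,\dots$. For ILW, Chapouto, Li and Oh \cite{CLO} proved invariance for $\sigma=\frac32,2,\frac52,\dots$, and the case $\sigma=1$ was announced in \cite{CLOP}. Li, Oh and Zheng \cite{LOZ} constructed the Gibbs measure ($\sigma=\frac12$) and invariant dynamics for it, without uniqueness. Further invariant measures were obtained from integrability by Chapouto and Forlano \cite{CF} for KdV and by Tzvetkov \cite{Tz23} for BO. The latter exist at every regularity, and their absolute continuity with respect to Gaussian measures is stated there as a conjecture. The problem of finding such additional measures for ILW is raised in \cite[Subsection 1.1]{CLO}. Theorem \ref{THM:1} solves it, with measures equivalent to Gaussians.

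When $\sigma=\frac12$, we recover the Gibbs measure of \cite{LOZ} (up to normalizations), now under the deterministic flow. Below, $P_N$ is the projection onto $|n|\le N$ and integrals over $\T$ are normalized.

\begin{corollary}\label{COR:Gibbs}
For $\sigma=\frac12$, one can take
\[
R_\delta(u)=\lim_{N\to\infty}\Big(\sum_{n=1}^Nn(\coth(\delta n)-1)|\ft u(n)|^2-\frac13\int_\T(P_Nu)^3\Big),
\]
with the limit taken in probability along dyadic $N$. Let $\cM(u)=\sum_{n\ge1}(|\ft u(n)|^2-\frac1n)$ be the renormalized mass. Then $\chi(\cM)e^{-R_\delta}d\mu_{1/2}$ is invariant under $\Phi_t^\delta$ for every Borel function $\chi\ge0$.
\end{corollary}

Our second result does not require the equation to be integrable. Set
\[
\Omega_{K,t}=\{u\in H^s_0:\ \Phi_{t'}u\in B_K\text{ for all $t'$ between $0$ and $t$}\}.
\]
These sets are open, they exhaust $H^s_0$ as $K\to\infty$, and $\Phi_t(\Omega_{K,t})=\Omega_{K,-t}$.

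\begin{theorem}\label{THM:2}
Let $\sigma>0$ and let $A$ be admissible. For every $t\in\R$, the measure $(\Phi_t)_*\mu_\sigma$ is equivalent to $\mu_\sigma$. Its density belongs to $L^p(\Omega_{K,-t},\mu_\sigma)$ for all $K\ge 1$ and $p<\infty$.
\end{theorem}

The density is given in \eqref{formula}. Quasi-invariance for dispersive equations has been studied extensively since \cite{Tz15}; see, for example, \cite{OT,DT,GLT,FT}. Those works concern semilinear equations, whereas \eqref{pBO} is quasilinear and Theorem \ref{THM:2} includes measures carried by distributions.

Lastly, we let the depth tend to infinity.

\begin{theorem}\label{THM:3}
Let $\sigma>0$, $K\ge1$ and $t\in\R$. As $\delta\to\infty$, the densities $e^{-R_\delta}$ converge in $L^p(B_K,\mu_\sigma)$, $p<\infty$, to an invariant density $e^{-R_\infty}$ for BO. Moreover, $(\Phi^\delta_t)_*\mu_\sigma\to(\Phi^\infty_t)_*\mu_\sigma$ in total variation.
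\end{theorem}

The starting point is the idea of Ifrim and Saut \cite{IS} and of Chapouto, Li, Oh and Pilod \cite{CLOP} to regard ILW as BO plus a harmless linear term. We use it twice.

First, we use it on the spectral problem. We follow one eigenvalue of an ILW Lax operator whose free resolvent is that of BO, up to terms decaying exponentially in frequency. A contour integral of this eigenvalue gives a conserved energy at the $H^\sigma$-level for any real $\sigma>0$. Its non-Gaussian part is exponentially integrable on balls of $H^s_0$ (Section \ref{SEC:3}).

Second, we use it on the dynamics. We add to the energy a small multiple of a high-order conservation law of BO, which makes the samples regular, and we replace $X$ by the commuting flows of BO while keeping $A$. This reduces the theorems to a computation in finite dimensions (Section \ref{SEC:4}).

\begin{remark}
Several tools are borrowed. The Lax operator comes from \cite{SAK,KAS}, in the self-adjoint form of Harrop-Griffiths, Killip and Vi\c san \cite{HKV}. Integration in the spectral parameter to reach fractional regularities is used in \cite{KVZ,KLV,HKV}. The commuting flows are those of \cite{GK,KLV}, and such flows were applied to invariant measures in \cite{KMV,CF}. Approximating a rough measure by smoother ones goes back to \cite{QV}. Our $L^p$-bound on densities is Cruzeiro's argument \cite{Cr}, applied to a modified energy as in \cite{OT}.
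\end{remark}

\begin{remark}
Multiplying the covariance of $\mu_\sigma$ by a constant affects only constants in the proofs. The sign convention of \cite{CLOP} is obtained by $u\mapsto-u$. Our estimates degenerate as $\delta\to0$, and we make no claim about the shallow-water limit.
\end{remark}

\section{Notation, Gaussian bounds, and preliminary estimates}

We write $\langle f,g\rangle=\int_\T f\cj g$, $D=-i\dx$, and $\Pi$ for the projection onto $n\ge0$. The letters $M,N$ denote dyadic integers, and $f_M$ is the part of $f$ with frequencies $M/2<|n|\le M$. For a multilinear form $T$, we write $T(u)=T(u,\dots,u)$ and denote its differential by $dT(u)[h]$.

Fix $K\ge1$ and $\delta_0>0$, and let $\delta_0\le\delta\le\infty$ and $0\le\eps\le1$. Unless stated otherwise, constants may depend on $\sigma,s,K,\delta_0$, but not on $\delta$ or $\eps$.

We use the following known results.

\begin{proposition}\label{PROP:known}
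Let $-\frac12<s<0$.

\textup{(i) \cite{GL}} For admissible $A$, the solution map of \eqref{pBO} on smooth data extends to a continuous map from $H^s_0$ to $C([-T,T];H^s_0)$, for every $T>0$.

\textup{(ii) \cite{GL}} For $u\in H^s_0$, we have $\Phi^\delta_tu\to\Phi^\infty_tu$ in $C([-T,T];H^s_0)$ as $\delta\to\infty$.

\textup{(iii) \cite[Theorem 1.1]{HKV}} For $0<\delta<\infty$, we have $\sup_{t\in\R}\|\Phi^\delta_tu\|_{H^s}\le C(\delta,\|u\|_{H^s})$.
\end{proposition}

Part (iii) is stated in \cite{HKV} for smooth solutions and extends by (i).

Fix an integer $r\ge\sigma+4$, put $k=r+1$, and set
\[
w(\tau)=\tau^{2\sigma}+\eps\tau^{2k},\qquad Q(u)=\sum_{n\ge1}w(n)|\ft u(n)|^2,\qquad u^\eps=\sum_{n\ne0}\frac{g_n}{w(|n|)^{1/2}}e^{inx}.
\]
Thus $u^0$ has law $\mu:=\mu_\sigma$. Almost surely, $u^\eps\in H^r$ for $\eps>0$, and $u^\eps\to u^0$ in $H^s$ as $\eps\to0$. Note that
\begin{equation}\label{w}
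w(\tau)\les(\tau/N)^{2\sigma}w(N)\ \text{ for }\tau\les N,\qquad w(b\tau)\le b^{2k}w(\tau)\ \text{ for }b\ge1.
\end{equation}
For a real mean-zero $f$, let $W(f)$ be the least $W\ge1$ such that, for all $M$,
\begin{equation}\label{W}
w(M)^{\frac12}\|\Pi f_M\|_{L^\infty}\le WM^{\frac{1+\gamma}2},\qquad w(M)^{\frac12}\|f_M\|_{L^2}\le2^{k+2}M^{\frac12}+W.
\end{equation}

\begin{lemma}\label{LEM:W}
Let $y=P_Ju^\eps$ with $J\le\infty$, and let $A$ be admissible with $\|A\|\le1$. Then $\PP(W(y)+W(Ay)>b)\les e^{-cb^2}$, uniformly in $J$ and $A$.
\end{lemma}

\begin{proof}
Let $f$ be $y$ or $Ay$. Each value of $w(M)^{1/2}\Pi f_M$ is a Gaussian of variance $O(M)$. By Bernstein's inequality, the supremum is comparable to the maximum over $O(M)$ points. So the first bound in \eqref{W} fails for $W=b$ with probability $\les Me^{-cb^2M^\gamma}$. Next, $w(M)\|f_M\|_{L^2}^2\le2^{2k+1}\sum_{M/2<n\le M}|g_n|^2$. Since $\E e^{|g_n|^2/2}=2$, the last sum exceeds $4M+b^2$ with probability at most $e^{-M-b^2/2}$. It remains to sum in $M$.
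\end{proof}

For $\tau\ge1$, put $Z_\tau=(|D|+\tau)^{-1/2}$. For a mean-zero $f$, define
\[
\alpha_\tau(f)=\sum_M\|Z_\tau f_M\|_{L^2},\qquad\vartheta_\tau(f)=\sum_M\|Z_\tau f_MZ_\tau\|_{L^2\to L^2},
\]
where $f_M$ acts by multiplication in the second sum.

\begin{lemma}\label{LEM:op}
We have
\begin{equation}\label{op1}
\|Z_\tau f_MZ_\tau\|\les(\tau+M)^{-\frac12}\min\Big(\log^{\frac12}\big(2+\tfrac M\tau\big)\|f_M\|_{L^2},\ \tau^{-\frac12}\|f_M\|_{L^\infty}\Big).
\end{equation}
In particular, there is $C_1=C_1(s)$ such that
\begin{equation}\label{op2}
\alpha_\tau(f)+\vartheta_\tau(f)\le C_1\tau^{-\gamma}\|f\|_{H^s}.
\end{equation}
\end{lemma}

\begin{proof}
The first bound is the Hilbert-Schmidt norm, since
\[
\sum_{n\in\Z}\frac1{(|n|+\tau)(|n+j|+\tau)}\les\frac{\log(2+|j|/\tau)}{\tau+|j|}.
\]
For the second, either the input or the output frequency exceeds $M/4$ in modulus. Summing the first bound with $\|f_M\|_{L^2}\les M^{1/2-\gamma}\|f\|_{H^s}$ gives \eqref{op2}.
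\end{proof}

The next lemma is the basic estimate of the paper. Given $N$ and $\ell\ge2$, write
\[
f^\hi=\sum_{N/(2\ell)<M\le2N}f_M,\qquad f^\lo=\sum_{M\le N/(2\ell)}f_M.
\]

\begin{lemma}\label{LEM:pair}
Let $f,h\in B_K$ with $W(f),W(h)\le W$. For $1\le\tau\les N$,
\begin{equation}\label{pair}
\alpha_\tau(f^\hi)\vartheta_\tau(h)+\vartheta_\tau(f^\hi)\alpha_\tau(h)\les\ell^{k+1}Ww(N)^{-\frac12}N^{\frac\gamma2}\tau^{-\frac12-\gamma}.
\end{equation}
The same holds after applying $\Pi$ to $f$ or $h$, or deleting some of their dyadic blocks.
\end{lemma}

\begin{proof}
By \eqref{w}, \eqref{W} and the $L^\infty$-bound in \eqref{op1},
\[
\alpha_\tau(f^\hi)\les\ell^{k+1}w(N)^{-\frac12}(1+WN^{-\frac12}),\qquad
\vartheta_\tau(f^\hi)\les\ell^{k+1}Ww(N)^{-\frac12}N^{\frac\gamma2}\tau^{-\frac12}.
\]
The second bound and \eqref{op2} control the second product in \eqref{pair}. As $\sigma>2\gamma$, we have $\|h_M\|_{L^\infty}\les WM^{1/2-\gamma}$, and \eqref{op1} gives $\vartheta_\tau(h)\les W\tau^{-1/2-\gamma}$. Use this against the term $1$ in the bound for $\alpha_\tau(f^\hi)$. Against the term $WN^{-1/2}\les W\tau^{-1/2}$, use $\vartheta_\tau(h)\les\tau^{-\gamma}$. The last claim holds because only the sizes of the individual blocks were used.
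\end{proof}

\section{Conserved energies and nonlinear estimates}\label{SEC:3}

\subsection{A conserved eigenvalue}

For $n\ne0$, set
\[
c_n=\frac1{1-e^{-2\delta n}},\qquad x_n=nc_n\ge0,
\]
with $c_n=\ind_{n>0}$ when $\delta=\infty$. For $n\ge1$, we have
\begin{equation}\label{cn}
1\le c_n\le c_1\les1,\qquad |c_{-n}|=c_n-1\les e^{-2\delta_0n},\qquad x_n=n+x_{-n}.
\end{equation}
Thus these numbers differ from their BO values by exponentially small amounts. For $z,\zeta\in\mathbb C$ and $0\le\theta\le1$, let $G$ be the Fourier multiplier with symbol
\[
G(n)=\frac{c_n}{z-x_n+c_n\zeta}\quad(0<|n|\le N),\qquad G(0)=\frac\theta\zeta,\qquad G(n)=0\quad(|n|>N).
\]
For $\ell\ge2$ and mean-zero $f_1,\dots,f_\ell$ (here the subscripts label functions, not blocks), define
\begin{equation}\label{Lam}
\Lambda^{(N)}_\ell(z;f_1,\dots,f_\ell)=(-1)^\ell\int_0^1\operatorname*{Res}_{\zeta=0}\ \zeta^{-1}\big\langle Gf_{\ell-1}G\cdots f_2Gf_1,\cj{f_\ell}\big\rangle\,d\theta .
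\end{equation}
The inner product is the sum
\begin{equation}\label{path}
\sum_{|n_1|,\dots,|n_{\ell-1}|\le N}G(n_1)\cdots G(n_{\ell-1})\,\ft f_1(n_1)\ft f_2(n_2-n_1)\cdots\ft f_\ell(-n_{\ell-1})
\end{equation}
over paths from $0$ to $0$ with heights $n_j$. Hence $\Lambda_\ell^{(N)}$ is a homogeneous polynomial of degree $\ell-1$ in the quantities $c_n/(z-x_n)$, $0<|n|\le N$. On trigonometric polynomials it is independent of $N$ for large $N$, and we denote it by $\Lambda_\ell$. We set $\Lambda_1=0$.

\begin{lemma}\label{LEM:cons}
For every real mean-zero trigonometric polynomial $u$ and every $\ell\ge2$,
\begin{equation}\label{cons}
d\Lambda_\ell(z;u)[\Tdl\dx^2u]=d\Lambda_{\ell-1}(z;u)[\dx(u^2)]
\end{equation}
as rational functions of $z$.
\end{lemma}

\begin{proof}
The case $\delta=\infty$ follows by taking a limit, so let $\delta<\infty$. It suffices to take $z=-\tau<0$ and, by homogeneity, $u$ small in $L^\infty$. Let $S=e^{-2\delta D}$, and consider the self-adjoint operator
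\[
\cL=D+\tau(1-S)-u\qquad\text{on }L^2(\T).
\]
The symbol $n+\tau(1-e^{-2\delta n})$ vanishes at $n=0$ and has modulus at least $1$ elsewhere. So $\cL$ has exactly one eigenvalue $\Lambda$ in $|\zeta|<\frac12$. It is simple and analytic in $u$.

On the nonzero modes, $G$ with $N=\infty$ is the resolvent of $\cL$ at $u=0$. Let $\cL_\perp$ be the compression of $\cL$ to those modes. By the Schur complement formula, $\Lambda$ is the root of $\zeta=\Xi(\zeta)$, where $\Xi(\zeta)=\langle(\zeta-\cL_\perp)^{-1}u,u\rangle$. The argument principle and an integration by parts give
\[
\Lambda=-\frac1{2\pi i}\oint_{|\zeta|=\frac12}\log\Big(1-\frac{\Xi}\zeta\Big)d\zeta
=\frac1{2\pi i}\oint_{|\zeta|=\frac12}\int_0^1\sum_{j\ge1}\Big(\frac\theta\zeta\Big)^{j-1}\Xi^j\,d\theta\,\frac{d\zeta}\zeta .
\]
The Neumann series for $\Xi$ runs over the paths with nonzero heights. The $j$th term above therefore runs over the paths with $j-1$ intermediate visits to $0$. Hence $\Lambda=\sum_\ell\Lambda_\ell(z;u)$.

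Let $\psi$ be a normalized eigenfunction. Both $\psi$ and $S\psi$ are smooth, since $G$ gains a derivative and $SG$ is bounded. Put $\varrho=|\psi|^2$ and $q=\cj\psi S\psi$, so that $d\Lambda[h]=-\int h\varrho$. The eigenvalue equation $D\psi=(u+\Lambda-\tau)\psi+\tau S\psi$ yields
\begin{equation}\label{rho}
D\varrho=\tau(q-\cj q),\qquad 2\Re(\cj\psi D\psi)=2(u+\Lambda-\tau)\varrho+\tau(q+\cj q).
\end{equation}
Writing out the convolutions shows that $\ft q(n)=e^{-2\delta n}\,\ft{\cj q}(n)$. The first identity in \eqref{rho} then gives $\Tdl\dx\varrho=-\tau(q+\cj q)$ up to a constant. With the second identity, we obtain
\[
\int\varrho\,\big(\Tdl\dx^2u-\dx(u^2)\big)=\int u_x(\Tdl\dx\varrho-2u\varrho)
=2(\Lambda-\tau)\int u_x\varrho-2\int u_x\Re(\cj\psi D\psi).
\]
The last two integrals vanish, because $\langle[\cL,D^j]\psi,\psi\rangle=0$ for $j=1,2$. Thus $d\Lambda[\Tdl\dx^2u-\dx(u^2)]=0$, and the homogeneous parts of this identity are \eqref{cons}.
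\end{proof}

\subsection{The energies}

Let $\kappa$ be a dyadic integer to be fixed below. For $N\ge\kappa$, let $\Gamma_N$ be the boundary of $\{\Re z>-\kappa,\ |z|<4c_1N\}$. It encloses all $x_n$ with $|n|\le N$, and $|z-x_n|\ge\frac13(|z|+x_n)$ on it. We compute the residue in \eqref{Lam} on the circle $|\zeta|=|z|/(6c_1)$. By \eqref{cn}, we then have
\begin{equation}\label{G}
|G(n)|\le\frac{C_*}{|z|+|n|}\qquad(n\in\Z,\ z\in\Gamma_N),
\end{equation}
with $C_*=C_*(\delta_0)$. Consequently, for $N'\le N$, $z\in\Gamma_N$ and $\tau=|z|$,
\begin{equation}\label{basic}
|\Lambda_\ell^{(N')}(z;f_1,\dots,f_\ell)|\le C_*^{\ell-1}\alpha_\tau(f_1)\vartheta_\tau(f_2)\cdots\vartheta_\tau(f_{\ell-1})\alpha_\tau(f_\ell).
\end{equation}
Fix $\kappa$ so that $C_*C_1K\kappa^{-\gamma}\le\frac14$. By \eqref{op2}, each interior factor in $B_K$ then contributes at most $\frac14$.

Define
\[
E^{(N)}_\ell=\frac1{2\pi i}\oint_{\Gamma_N}F(z)\Lambda_\ell^{(N)}(z)\,dz,\qquad F(z)=(z+2\kappa)^{2\sigma}-4\sigma\kappa(z+2\kappa)^{2\sigma-1}.
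\]
These forms are real on real functions, and $\Gamma_N$ may be replaced by $\Gamma_{N'}$ for any $N'\ge N$. Let $E_\ell=\lim_NE_\ell^{(N)}$ and $E=\sum_{\ell\ge2}E_\ell$. Since $F(n)=n^{2\sigma}+O(n^{2\sigma-2})$, it follows from \eqref{cn} that
\begin{align}
E_2(u)&=\sum_{n\ne0}c_nF(x_n)|\ft u(n)|^2=\sum_{n\ge1}\big(n^{2\sigma}+O(n^{2\sigma-2})\big)|\ft u(n)|^2,\label{E2}\\
E_3(u)&=-\sum_{n_1,n_2\ne0}b(n_1,n_2)\,\ft u(n_1)\ft u(n_2-n_1)\ft u(-n_2).\label{E3}
\end{align}
Here $b(m,n)=c_mc_nF[x_m,x_n]$, and $F[\cdot,\cdot]$ is the divided difference.

We also need the conservation laws of BO. Let $L_uf=Df-\Pi(uf)$ be its Lax operator on $\Pi L^2$, and set
\[
I_j(u)=\|L_u^j\Pi u\|_{L^2}^2 .
\]
The homogeneous parts of $\eps I_k$ are given by the same contour integrals, with $F(z)=\eps z^{2k}$, with $G(n)=\ind_{0\le n\le N}(z-n)^{-1}$, and without the average in $(\zeta,\theta)$. Thus \eqref{G} and \eqref{basic} hold for them too, and their cubic part is \eqref{E3} with $\delta=\infty$.

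From now on, $\cE$ stands for either $E$ or $\eps I_k$. In both cases, $|F(z)|\les w(|z|)$ on $\Gamma_N$.

Let $N\ge2\kappa$. The difference $\cE_\ell^{(N)}-\cE_\ell^{(N/2)}$ involves only the paths in \eqref{path} with $N/2<\max|n_j|\le N$. Such a path has a step larger than $N/(2\ell)$ on its way to an extreme height, and another one on its way back. No step exceeds $2N$. Split each argument as $f^\lo+f^\hi$, and group the terms by the first two positions where $f^\hi$ occurs. We obtain:

\smallskip
\noindent$(*)$ \emph{The difference $\cE_\ell^{(N)}-\cE_\ell^{(N/2)}$ is a sum of at most $\ell^2$ such differences, in each of which two designated arguments are replaced by $f^\hi$, and some others by $f^\lo$.}

\smallskip
Each term in $(*)$ is estimated by \eqref{basic} on $\Gamma_N$.

\begin{lemma}\label{LEM:smooth}
The functional $E$ is $C^1$ on $B_K\cap H^{\sigma+1}$, and its differential is bounded on subsets which are bounded in $H^{\sigma+1}$. For trigonometric polynomials $u\in B_K$,
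\begin{equation}\label{consE}
dE(u)[X(u)+A_\delta u]=0.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{op1}, $\alpha_\tau(f^\hi)+\vartheta_\tau(f^\hi)\les(\ell/N)^{\sigma+1}\|f\|_{H^{\sigma+1}}$. Also, $\int_{\Gamma_N}|F||dz|\les N^{2\sigma+1}$. Suppose that all arguments lie in $B_K$ and are bounded in $H^{\sigma+1}$. Then $(*)$ bounds $E_\ell^{(N)}-E_\ell^{(N/2)}$ by $\ell^C4^{-\ell}N^{-1}$, while $E_\ell^{(\kappa)}=O(4^{-\ell})$. So the series for $E$ and $dE$ converge absolutely and uniformly. To get \eqref{consE}, multiply \eqref{cons} by $F$, integrate over a large contour, and sum in $\ell$.
\end{proof}

\subsection{Nonlinear estimates}

Let $Q_\cE(u)$ be $\sum_{n\ge1}n^{2\sigma}|\ft u(n)|^2$ if $\cE=E$, and $\eps\sum_{n\ge1}n^{2k}|\ft u(n)|^2$ if $\cE=\eps I_k$. The truncated non-Gaussian part of $\cE$ is
\[
\cR_\cE^{(N)}(u)=(\cE_2+\cE_3-Q_\cE)(P_Nu)+\sum_{\ell\ge4}\cE_\ell^{(N)}(u).
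\]
Let $Y^{(N)}(u)$ denote either $\cR_\cE^{(N)}(u)$ or $d\cR_\cE^{(N)}(u)[Au]$, where $A$ is admissible and $\|A\|\le1$. By \eqref{basic}, $Y^{(N)}$ is continuous on $B_K$ and bounded there by a constant depending on $N$.

\begin{proposition}\label{PROP:exp}
There are $c,C>0$ such that, for $\kappa\le N\le N'$ and $y=P_Ju^\eps$ with $J\le\infty$,
\[
\E\Big[\ind_{B_K}(y)\exp\big(cN^{\frac\gamma2}|Y^{(N')}(y)-Y^{(N)}(y)|\big)\Big]\le C .
\]
\end{proposition}

\begin{proof}
Let $W=W(y)+W(Ay)$. All arguments of the multilinear forms below are $y$ or $Ay$. The estimates in terms of $W$ are made on the event $y\in B_K$.

\smallskip
\noindent$\bullet$ \textbf{Quadratic terms.} By \eqref{E2} and \eqref{W}, the block of frequency $N$ contributes $O(N^{-2}(N+W^2))$.

\smallskip
\noindent$\bullet$ \textbf{Terms of degree $\ell\ge4$.} In \eqref{basic}, there are two end positions and at least two interior positions. We can therefore match the two designated positions in $(*)$ with two further positions, so that each pair consists of one end position and one interior position. Apply Lemma \ref{LEM:pair} to both pairs. The other $\ell-4$ factors are interior ones. Using \eqref{w} and $\sigma>\gamma$, we get
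\[
|\cE_\ell^{(N)}-\cE_\ell^{(N/2)}|\les\ell^C4^{-\ell}W^2N^\gamma\int_{\Gamma_N}\frac{w(|z|)}{w(N)}|z|^{-1-2\gamma}|dz|\les\ell^C4^{-\ell}W^2N^{-\gamma}.
\]
Hence the non-cubic part of $Y^{(N')}-Y^{(N)}$ is $O(N^{-\gamma}W^2)$.

\smallskip
\noindent$\bullet$ \textbf{Cubic terms.} Among three nonzero frequencies with sum zero, one is strictly largest in modulus. Sorting \eqref{E3} by this frequency gives
\[
\cE_3(P_Nu)=\sum_{n=1}^N2\Re\big(\cB_n(u,u)\cj{\ft u(n)}\big),
\]
where
\[
\cB_n(f,h)=-\sum_{0<m<n}\big(b(m,n)+b(-m,-n)+b(n-m,-m)\big)\ft f(m)\ft h(n-m).
\]
We claim that, for $N\ge2\kappa$ and $f,h\in\{y,Ay\}$,
\begin{equation}\label{B}
\sum_{N/2<n\le N}\frac{|\cB_n(f,h)|^2}{w(n)}\les W^2N^{-\gamma}.
\end{equation}

We start with $b(m,n)$. Let $\phi$ have frequencies in $(N/2,N]$ and $\|\phi\|_{L^2}=1$. The contribution of $b(m,n)$ to $\sum_n\cB_n\cj{\ft\phi(n)}$ is
\[
-\frac1{2\pi i}\oint_{\Gamma_N}F(z)\big\langle G\,(\Pi h)\,G\,\Pi f,\phi\big\rangle dz,
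\]
with $G$ taken at $\zeta=0$ on the positive frequencies. One of $m$ and $n-m$ exceeds $N/4$. So, with $\ell=3$, we may replace $(f,h)$ by the sum of $(f^\hi,h)$ and $(f^\lo,h^\hi)$. By Lemma \ref{LEM:pair} and $\alpha_\tau(\phi)\les N^{-1/2}$, the integral is bounded by
\[
Ww(N)^{\frac12}N^{\frac{\gamma-1}2}\int_{\Gamma_N}\frac{w(|z|)}{w(N)}|z|^{-\frac12-\gamma}|dz|\les Ww(N)^{\frac12}N^{-\frac\gamma2}.
\]
By duality, this is acceptable for \eqref{B}.

The other two coefficients involve a negative height. The numbers $x_{-m}$ are bounded, so $|F[x_j,x_{-m}]|\les w(j)/j$ for $j\ge1$. By \eqref{cn}, both coefficients are thus $O(e^{-2\delta_0m}w(n-m)/(n-m))$. Since $n/(n-m)\le m+1$, their contribution to $w(n)^{-1/2}|\cB_n|$ is at most
\[
\frac Cn\sum_{0<m<n}e^{-\delta_0m}|\ft f(m)|\,w(n-m)^{\frac12}|\ft h(n-m)|.
\]
By Young's inequality and \eqref{W}, they contribute $O(N^{-2}\sum_{M\le N}(M+W^2))$ to \eqref{B}. This proves the claim.

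The cubic part of $Y^{(N')}(y)-Y^{(N)}(y)$ has the form
\[
\mathcal C=\sum_{N<n\le\min(N',J)}2\Re\big(\beta_n\cj{g_n}\big)w(n)^{-\frac12}.
\]
Here $\beta_n$ is either $\cB_n(y,y)$ or $\cB_n(Ay,y)+\cB_n(y,Ay)-ia(n)\cB_n(y,y)$. In both cases it depends only on $g_1,\dots,g_{n-1}$. Put $V=\sum|\beta_n|^2/w(n)$, with the same range of $n$. Integrating out the Gaussians from the top down gives $\E\,e^{\eta\mathcal C-\eta^2V}=1$ for all real $\eta$. By the Cauchy-Schwarz inequality and \eqref{B},
\[
\E\big[\ind_{B_K}(y)e^{\eta\mathcal C}\big]\le\E\big[\ind_{B_K}(y)e^{4\eta^2V}\big]^{\frac12}\le\E\big[e^{C\eta^2N^{-\gamma}W^2}\big]^{\frac12}.
\]
Take $\eta=\pm2cN^{\gamma/2}$ with $c$ small. Lemma \ref{LEM:W} and one more application of Cauchy-Schwarz finish the proof.
\end{proof}

It follows that $Y=\lim_NY^{(N)}$ exists in $L^p$ on the event $y\in B_K$, and that
\begin{equation}\label{tail}
\|\ind_{B_K}(Y-Y^{(N)})(y)\|_{L^p(\PP)}\les_pN^{-\frac\gamma2},\qquad\E\big[\ind_{B_K}e^{p|Y|}(y)\big]\les_p1
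\end{equation}
for all $p<\infty$. For the second bound, choose $N$ with $cN^{\gamma/2}\ge p$ and recall that $Y^{(N)}$ is bounded.

Given an admissible $A$, write $A=A_\delta+A'$ and define
\[
\mathbf R_\eps=\cR_E+\cR_{\eps I_k},\qquad\mathbf H_\eps(u)=d\cR_E(u)[A'u]+d\cR_{\eps I_k}(u)[Au],
\]
as the limits of the corresponding truncations. Both satisfy \eqref{tail}, with constants also depending on an upper bound for $\|A\|$. For fixed $N$, their truncations converge uniformly on $B_K$ to those of $\mathbf R_0$ and $\mathbf H_0$ as $\eps\to0$. On trigonometric polynomials in $B_K$, we have
\begin{equation}\label{QR}
E+\eps I_k=Q+\mathbf R_\eps .
\end{equation}
We set $R_\delta=\mathbf R_0$. It does not depend on $A$. Note also that $\mathbf H_0=0$ when $A=A_\delta$.

\section{Transport of Gaussian measures}\label{SEC:4}

\subsection{Commuting flows}

For $-\lambda$ below the spectrum of $L_u$, let
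\[
m=(L_u+\lambda)^{-1}\Pi u,\qquad h_\lambda(u)=\langle m,\Pi u\rangle,\qquad X_\lambda(u)=\dx\big(\lambda u-\lambda^2(m+\cj m+|m|^2)\big).
\]
We recall from \cite{GK,KLV} that the $L^2$-gradient of $h_\lambda$ is $m+\cj m+|m|^2$, and that the functionals $h_\lambda$ Poisson commute:
\[
dh_{\lambda'}(u)[\dx\nabla h_\lambda(u)]=0.
\]
In particular, $X_\lambda$ is a Hamiltonian vector field. The $I_j$ are translation invariant and occur as coefficients in the expansion of $h_{\lambda'}$ in powers of $1/\lambda'$. Hence, for smooth $u$,
\begin{equation}\label{comm}
dI_j(u)[X_\lambda(u)]=0,\qquad j\ge0 .
\end{equation}

Let $V_J=P_JH^s_0$. We approximate \eqref{pBO} by
\begin{equation}\label{Gal}
\dt y=P_JX_\lambda(y)+Ay,\qquad y\in V_J,
\end{equation}
and denote the local flow of \eqref{Gal} by $\Psi_t$. Being Hamiltonian, it preserves the Lebesgue measure on $V_J$.

\begin{lemma}\label{LEM:approx}
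Given $K_1,T\ge1$, there are $K_2$ and $\lambda_0$ such that the following holds for $\lambda\ge\lambda_0$, with constants that may depend on $K_1$, $T$ and $A$.

\textup{(i)} On the ball $\|u\|_{H^r}<K_2$, the map $X_\lambda-\lambda\dx$ is Lipschitz into $H^r$, and $\|X_\lambda(u)-X(u)\|_{H^{r-3}}\les\lambda^{-1}$.

\textup{(ii)} Let $\|u\|_{H^r}\le K_1$. For all large $J$, the trajectory $\Psi_tP_Ju$ stays in this ball for $|t|\le T$, and
\[
\limsup_{J\to\infty}\sup_{|t|\le T}\|\Psi_tP_Ju-\Phi_tu\|_{L^2}\les\lambda^{-1}.
\]
\end{lemma}

\begin{proof}
(i) Let $K_2$ be arbitrary for the moment, and let $\lambda\gg K_2$. For $1\le j\le r$, the Neumann series shows that $(L_u+\lambda)^{-1}$ has norm $O(\lambda^{-1})$ on $\Pi H^j$ and maps $\Pi H^j$ boundedly into $H^{j+1}$, with Lipschitz dependence on $u$. This gives the first claim. With $v=\Pi u$, we have
\begin{gather*}
m=\lambda^{-1}v-\lambda^{-2}L_uv+\lambda^{-2}(L_u+\lambda)^{-1}L_u^2v,\\
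L_uv+\cj{L_uv}-|v|^2=|D|u-u^2+\text{const}.
\end{gather*}
These identities give the second claim.

(ii) Consider first $\dt y=X_\lambda(y)+Ay$ with $y(0)=u$. After removing $\lambda\dx$ by a translation, this is an ODE in $H^r$. By \eqref{comm} with $j=0$, it conserves the $L^2$-norm.

The function $L_y^r\Pi y-D^r\Pi y$ is a finite sum of $p$-linear terms in $y$, $2\le p\le r+1$, each containing $r+1-p$ derivatives. By the Gagliardo-Nirenberg inequality, such a term is bounded in $L^2$ by $C(\|y\|_{L^2})\|y\|_{H^r}^{1-(p-1)/(2r)}$. The same bound holds, up to a factor $\|A\|$, if one $y$ is replaced by $Ay$. Hence
\[
1+I_r(y)\sim1+\|y\|_{H^r}^2,\qquad|dI_r(y)[Ay]|\les1+I_r(y).
\]
By \eqref{comm} and Gronwall's inequality, $\|y(t)\|_{H^r}\le K_2-1$ for $|t|\le T$, with $K_2$ independent of $\lambda$. This fixes $K_2$, and then $\lambda_0$. By the Lipschitz bound in (i) and Gronwall's inequality, $\Psi_tP_Ju\to y(t)$ in $C([-T,T];H^r)$.

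Finally, $y$ solves \eqref{pBO} up to an error which is $O(\lambda^{-1})$ in $L^2$. For any smooth solution $u'$ of \eqref{pBO}, the $L^2$-energy estimate gives
\[
\frac d{dt}\|y-u'\|_{L^2}^2\les\|\dx y\|_{L^\infty}\|y-u'\|_{L^2}^2+\lambda^{-1}\|y-u'\|_{L^2}.
\]
Let $u'(0)\to u$ in $L^2$ and use Proposition \ref{PROP:known}\,(i).
\end{proof}

\subsection{Almost conservation of the energy}

With $K_2$ as above, let
\[
O=\{y\in V_J\cap B_K:\ \|y\|_{H^r}<K_2\}.
\]
Admissible operators annihilate $dQ_\cE$, in the sense that $dQ_\cE(y)[Ay]=0$. Hence \eqref{consE}, \eqref{QR} and \eqref{comm} show that solutions of \eqref{Gal} in $O$ satisfy
\begin{equation}\label{dE}
\frac d{dt}(Q+\mathbf R_\eps)(y)=\mathbf H_\eps(y)+e(y),
\end{equation}
where
\[
e(y)=dE(y)[P_JX_\lambda(y)-X(y)]-\eps\,dI_k(y)[(1-P_J)X_\lambda(y)].
\]

\begin{lemma}\label{LEM:err}
Fix $\eps>0$, $K_2$ and $p<\infty$. Then
\[
\limsup_{\lambda\to\infty}\ \limsup_{J\to\infty}\ \E\big[\ind_O\,e^{p|e|}(P_Ju^\eps)\big]\le1 .
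\]
\end{lemma}

\begin{proof}
Constants in this proof depend on $\eps$ and $K_2$. Since $r-3\ge\sigma+1$, Lemmas \ref{LEM:smooth} and \ref{LEM:approx}\,(i) bound the first term of $e$ by $C\lambda^{-1}+C_\lambda J^{-2}$.

Let $h=(1-P_J)X_\lambda(y)$. The quadratic part of $I_k$ does not contribute to $dI_k(y)[h]$. The remaining parts have at most $2k-1$ derivatives. In each of them, the frequency of $h$ is comparable to the largest frequency among the factors $y$. By Young's inequality,
\begin{equation}\label{err1}
|dI_k(y)[h]|\les\|h\|_{H^{k-1/4}}\|y\|_{H^{k-3/4}}.
\end{equation}

We now show that $h$ is controlled by the modes of $y$ near the cutoff. Define
\[
\|f\|_\omega=\|\omega\ft f\|_{\ell^2},\qquad\omega(n)=\frac{\langle n\rangle^{k-1/4}}{1+(J-|n|)_+}.
\]
If $|n_1|\ge|n_2|$, then $\omega(n_1+n_2)\les\omega(n_1)\langle n_2\rangle$. Therefore, uniformly in $J$,
\[
\|ff'\|_\omega\les\|f\|_\omega\|f'\|_{H^2}+\|f\|_{H^2}\|f'\|_\omega.
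\]
The function $m$ is smooth, is bounded in $H^3$, and solves $(D+\lambda)m=\Pi y+\Pi(ym)$. Thus $\|(D+\lambda)m\|_\omega\les\|y\|_\omega+\|m\|_\omega$, and the last term is absorbed when $\lambda$ is large. A second use of the product estimate gives
\begin{equation}\label{err2}
\|h\|_{H^{k-1/4}}\le\|X_\lambda(y)-\lambda\dx y\|_\omega\le C_\lambda\|y\|_\omega .
\end{equation}
For $y=P_Ju^\eps$, we have
\[
\E\|y\|_\omega^2\les\sum_{n=1}^J\frac{n^{-1/2}}{(1+J-n)^2}\les J^{-\frac12},\qquad\E\|y\|^2_{H^{k-3/4}}\les1 .
\]
By \eqref{err1} and \eqref{err2}, the second term of $e$ is at most $C_\lambda(J^{1/4}\|y\|_\omega^2+J^{-1/4}\|y\|_{H^{k-3/4}}^2)$. This is a sum $\sum_n\eta_n|g_n|^2$ with $\eta_n\ge0$ and $\sum\eta_n\le C_\lambda J^{-1/4}$. Its exponential moments $\prod_n(1-p\eta_n)^{-1}$ tend to $1$ as $J\to\infty$.
\end{proof}

\subsection{The transport formula}

\begin{proposition}\label{PROP:main}
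Let $A=A_\delta+A'$ be admissible. For each $t\in\R$, we have $(\Phi_t)_*\mu=f_t\mu$ for some $f_t>0$. For $1<p<\infty$,
\begin{equation}\label{Lp}
\|f_t\|_{L^p(\Omega_{K,-t},\mu)}\le C,
\end{equation}
where $C$ depends only on $\sigma,s,K,\delta_0,p$ and upper bounds for $|t|$ and $\|A\|$. For $\mu$-almost every $u\in\Omega_{K,t}$,
\begin{equation}\label{formula}
f_t(\Phi_tu)=e^{\Theta_t(u)},\qquad\Theta_t(u)=R_\delta(u)-R_\delta(\Phi_tu)+\int_0^t\mathbf H_0(\Phi_{t'}u)\,dt'.
\end{equation}
\end{proposition}

\begin{proof}
Let $I$ be the closed interval with endpoints $0$ and $t\neq 0$.

\smallskip
\noindent$\bullet$ \textbf{Step 1: approximation.} Put $\eps_j=1/j$, and choose $K_1=K_1(j)$ with $\PP(\|u^{\eps_j}\|_{H^r}>K_1)<1/j$. Take $K_2$ from Lemma \ref{LEM:approx}, then $\lambda_j$ large, and then $J_j$ large. Write $y_j=P_{J_j}u^{\eps_j}$, and let $\Psi^j$, $O_j$, $e_j$, $\mathbf R_j$, $\mathbf H_j$ be the corresponding objects. By Lemmas \ref{LEM:approx} and \ref{LEM:err} and the continuity of $\Phi$, we can arrange that
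\begin{equation}\label{seq}
\sup_{t'\in I}\|\Psi^j_{t'}y_j-\Phi_{t'}u^0\|_{H^s}\to0\ \text{ in probability},\qquad\E\big[\ind_{O_j}e^{j|e_j|}(y_j)\big]\le2,
\end{equation}
and that the trajectory stays in the ball $\|y\|_{H^r}<K_2$ with probability tending to $1$.

Let $U_j$ be the event that $\Psi^j_{t'}y_j\in O_j$ for all $t'\in I$, and let $U=\{u^0\in\Omega_{K,t}\}$. Along a subsequence, the convergence in \eqref{seq} is almost sure, and almost every point of $U$ lies in $U_j$ for all large $j$.

\smallskip
\noindent$\bullet$ \textbf{Step 2: the $L^p$-bound.} The law $\nu_j$ of $y_j$ has Lebesgue density proportional to $e^{-Q}$. Since $\Psi^j$ preserves volume, the law of $\Psi^j_{t'}y_j$ restricted to $U_j$ is $f_{j,t'}\nu_j$, where $f_{j,t'}$ is supported in $O_j$ and
\[
f_{j,t'}(\Psi^j_{t'}y_j)=e^{\Theta_{j,t'}},\qquad\Theta_{j,t'}=Q(\Psi^j_{t'}y_j)-Q(y_j).
\]
By \eqref{dE}, on $U_j$ we have
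\begin{equation}\label{Thj}
\Theta_{j,t'}=\mathbf R_j(y_j)-\mathbf R_j(\Psi^j_{t'}y_j)+\int_0^{t'}(\mathbf H_j+e_j)(\Psi^j_{t''}y_j)\,dt''.
\end{equation}
Let
\[
\mathsf M=\sup_{t'\in I}\int f_{j,t'}^p\,d\nu_j=\sup_{t'\in I}\E\big[\ind_{U_j}e^{(p-1)\Theta_{j,t'}}\big].
\]
This is finite, because $O_j$ is bounded in $V_{J_j}$. Insert \eqref{Thj} and use the convexity of the exponential, both for the three terms and for the time integral. The last expectation is then bounded by an average of integrals $\int_{O_j}e^{(p-1)\Upsilon}f_{j,t''}\,d\nu_j$, where $\Upsilon$ is $3|\mathbf R_j|$ or $3|t||\mathbf H_j+e_j|$. By H\"older's inequality, each of these is at most $\mathsf M^{1/p}(\int_{O_j}e^{p\Upsilon}d\nu_j)^{1/p'}$. Therefore
\begin{equation}\label{Lpj}
\mathsf M\le\int_{O_j}\big(e^{3p|\mathbf R_j|}+e^{3p|t||\mathbf H_j+e_j|}\big)d\nu_j\le C
\end{equation}
for $j\ge6p|t|$, by \eqref{tail} and \eqref{seq}. The constant does not depend on $j$.

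Let $\varphi\ge0$ be bounded and continuous on $H^s_0$. By \eqref{Lpj},
\[
\E[\ind_{U_j}\varphi(\Psi^j_ty_j)]\le C\,\E[\varphi(y_j)^{p'}]^{1/p'},
\]
and Fatou's lemma gives
\[
\int_{\Omega_{K,t}}\varphi(\Phi_tu)\,d\mu\le C\|\varphi\|_{L^{p'}(\mu)}.
\]
Thus $(\Phi_t)_*(\ind_{\Omega_{K,t}}\mu)$ has a density in $L^p(\mu)$. As $K$ is arbitrary, $(\Phi_t)_*\mu\ll\mu$, and \eqref{Lp} holds. The same is true for $-t$. Hence the two measures are equivalent, and
\begin{equation}\label{inverse}
f_t(\Phi_tu)f_{-t}(u)=1\qquad\text{for $\mu$-almost every }u.
\end{equation}

\smallskip
\noindent$\bullet$ \textbf{Step 3: the formula.} We claim that $\Theta_{j,t}\to\Theta_t(u^0)$ in probability on $U$. In \eqref{Thj}, replace $\mathbf R_j$ and $\mathbf H_j$ by their truncations at level $N$, and drop $e_j$. By Cauchy-Schwarz, \eqref{Lpj} with $p=2$, \eqref{tail} and \eqref{seq}, the resulting error is $O(N^{-\gamma/2}+j^{-1})$ in $L^1(U_j)$. By \eqref{Lp} and \eqref{tail}, $\Theta_t(u^0)$ is well defined on $U$, and truncating it costs $O(N^{-\gamma/2})$ in $L^1(U)$. For fixed $N$, the truncations are bounded, continuous, and uniformly convergent as $\eps\to0$. So the truncated expressions converge by \eqref{seq}, and the claim follows.

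A change of variables gives
\[
\E\big[\ind_{U_j}\varphi(\Psi^j_ty_j)e^{-\Theta_{j,t}}\big]\le\E[\varphi(y_j)].
\]
By Fatou's lemma along a further subsequence,
\[
\int_{\Omega_{K,t}}\varphi(\Phi_tu)e^{-\Theta_t(u)}d\mu\le\int\varphi\,d\mu .
\]
This means that $f_t(\Phi_tu)\le e^{\Theta_t(u)}$ almost everywhere on $\Omega_{K,t}$. Now apply this inequality with $-t$ at the point $\Phi_tu\in\Omega_{K,-t}$. Since $\Theta_{-t}(\Phi_tu)=-\Theta_t(u)$, the identity \eqref{inverse} yields the reverse inequality.
\end{proof}

\subsection{Invariance and quasi-invariance}

Theorem \ref{THM:2} is Proposition \ref{PROP:main} with $\delta=\infty$ and $A'=A$.

\begin{proof}[Proof of Theorem \ref{THM:1}]
Take $A=A_\delta$, so that $\mathbf H_0=0$. The flows $\Phi^\delta_t$ and $\Phi_t$ differ by a translation, which preserves $\mu$, $B_K$ and $R_\delta$. Hence the density $f^\delta_t$ of $(\Phi^\delta_t)_*\mu$ satisfies \eqref{Lp}, and
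\begin{equation}\label{cobound}
f^\delta_t(\Phi^\delta_tu)=e^{R_\delta(u)-R_\delta(\Phi^\delta_tu)}\qquad\text{almost everywhere on }\Omega_{K,t}.
\end{equation}
An invariant set $\Omega\subset B_K$ lies in $\Omega_{K,t}$ for every $t$. So \eqref{cobound} says that $\ind_\Omega e^{-R_\delta}\mu$ is invariant. The integrability of $e^{|R_\delta|}$ is \eqref{tail}.

By Proposition \ref{PROP:known}\,(iii), the invariant Borel sets
\[
\Omega_K=\Big\{u:\sup_{t\in\R}\|\Phi^\delta_tu\|_{H^s}<K\Big\},\qquad K=1,2,\dots,
\]
cover $H^s_0$. A combination of the finite measures $\ind_{\Omega_K}e^{-R_{\delta,\sigma,K}}\mu$ with suitable positive coefficients is then an invariant probability measure equivalent to $\mu$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{COR:Gibbs}]
For $\sigma=\frac12$, we have $F(z)=z$. Since $\Lambda^{(N)}_\ell=O(|z|^{1-\ell})$ at infinity, $E^{(N)}_\ell=0$ for $\ell\ge4$. Let $\mathsf c_n=\coth(\delta n)$, so that $c_n=\frac12(1+\mathsf c_n)$. Then \eqref{E2} becomes $E_2(u)=\sum_{n\ge1}n\,\mathsf c_n|\ft u(n)|^2$.

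In \eqref{E3}, the monomial with frequencies $m_1+m_2+m_3=0$ has coefficient $-c_{m_1}c_{-m_3}$. By the identity
\[
\mathsf c_{m_1}\mathsf c_{m_2}+\mathsf c_{m_2}\mathsf c_{m_3}+\mathsf c_{m_3}\mathsf c_{m_1}=-1,
\]
its symmetrization is $-\frac13$. This gives the formula for $R_\delta$. The formula does not involve $K$, so $e^{-R_\delta}\mu$ is invariant on all of $H^s_0$.

It remains to see that $\cM$ is conserved almost surely. The flows $\Psi^j$ conserve the $L^2$-norm. Moreover,
\[
\sum_{N<n\le J_j}\Big(|\ft y(n)|^2-\frac1{w(n)}\Big)
\]
is $O(N^{-1/2})$ in $L^2(\nu_j)$, uniformly in $j$. The truncation argument of Step 3 therefore gives $\cM(\Phi_tu)=\cM(u)$ for almost every $u\in\Omega_{K,t}$. Since $K$ is arbitrary and $\cM$ is translation invariant, the proof is complete.
\end{proof}

\section{Deep-water limit of the measures}

We now prove Theorem \ref{THM:3}. Take $\delta_0=1$. Then $\kappa$, $F$ and the constants in \eqref{tail} and \eqref{Lp} are the same for all $1\le\delta\le\infty$. The identity \eqref{cobound} also holds for $\delta=\infty$, so $e^{-R_\infty}$ is an invariant density for BO on every invariant subset of $B_K$.

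\smallskip
\noindent$\bullet$ \textbf{Part 1: the invariant densities.} Let $R_\delta^{(N)}=\cR_E^{(N)}$. For fixed $N$ and $\ell$, the form $E_\ell^{(N)}$ has finitely many coefficients, and they converge as $\delta\to\infty$. By \eqref{basic}, the form is $O_N(4^{-\ell})$ on $B_K$. Hence
\begin{equation}\label{unif}
R^{(N)}_\delta\to R_\infty^{(N)}\qquad\text{uniformly on }B_K.
\end{equation}
The first bound in \eqref{tail} then gives $R_\delta\to R_\infty$ in $L^p(B_K,\mu)$. The second bound upgrades this to $e^{-R_\delta}\to e^{-R_\infty}$ in $L^p(B_K,\mu)$.

\smallskip
\noindent$\bullet$ \textbf{Part 2: the transported measures.} Write $\Omega^\delta$ for the set $\Omega_{K,-t}$ associated with $\Phi^\delta$. By Proposition \ref{PROP:known}\,(ii), each $v\in\Omega^\infty$ lies in $\Omega^\delta$ for all large $\delta$, and $\Phi^\delta_{-t}v\to\Phi^\infty_{-t}v$. By \eqref{cobound},
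\[
\log f^\delta_t(v)=R_\delta(\Phi^\delta_{-t}v)-R_\delta(v)\qquad\text{almost everywhere on }\Omega^\delta.
\]
By \eqref{tail} and \eqref{Lp}, replacing $R_\delta$ by $R_\delta^{(N)}$ changes the right-hand side by $O(N^{-\gamma/2})$ in $L^1(\Omega^\delta,\mu)$, uniformly in $\delta$. After this replacement, it converges pointwise on $\Omega^\infty$, by \eqref{unif} and continuity. Thus $f_t^\delta\to f_t^\infty$ in measure on $\Omega^\infty$. Since $K$ is arbitrary, the convergence in measure holds on all of $H^s_0$. These functions are probability densities, so Scheff\'e's lemma gives convergence in $L^1(\mu)$, that is, in total variation. \qed

\end{document}
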